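\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\twp}{\operatorname{tw}^{+}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{A Grid Induced Minor Theorem\\ with Polynomial Dependence on the Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a graph of maximum degree at most $d$ with no $k \times k$-grid induced minor has treewidth $\OO(k^{28} d^{9})$.
The earlier bounds were $\OO(k^{10} + 2^{d^5})$, due to Korhonen, and $d^{c}$ with an exponent $c$ depending on $k$, due to Hickingbotham, Illingworth, Micek, and Walczak.
Whether the exponent of $d$ can be an absolute constant was asked by Bonnet, Hodor, Korhonen, and Masa\v{r}\'ik.
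For graphs on $n$ vertices we also prove the bound $\OO(k^{28} d \log^{19} n)$, whose dependence on $d$ is optimal up to the polylogarithmic factor.
It gives a $2^{\OO(\sqrt{n} \log^{10} n)}$ time algorithm for maximum weight independent set on graphs excluding any fixed planar induced minor.
\end{abstract}

\section{Introduction}
The induced minors of a graph are the graphs that can be produced from it by deleting vertices and contracting edges.
Allowing also the deletion of edges gives its minors.

Robertson and Seymour~\cite{RS5} proved that large treewidth forces a large grid minor.
Cliques show that it does not force a large grid induced minor, but Korhonen~\cite{Kor} proved that it does when the degrees are small: a graph of maximum degree at most $d$ with no $k \times k$-grid induced minor has treewidth $\OO(k^{10} + 2^{d^5})$.
Bonnet, Hodor, Korhonen, and Masa\v{r}\'ik~\cite{BHKM} obtained a bound of the form $d^{g(k,t)}$ for graphs that in addition have no $K_{t,t}$ subgraph.
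They asked~\cite[Question~1]{BHKM} which of the increasingly strong bounds
\[
d^{g(k)}, \qquad g(k) \cdot d^{k^{\OO(1)}}, \qquad g(k) \cdot d^{\OO(1)}, \qquad g(k) \cdot d
\]
hold without this assumption.
The first one was recently established by Hickingbotham, Illingworth, Micek, and Walczak~\cite[Theorem~1.6]{HIMW}, as an application of their work on asymptotic dimension.
We establish the second and the third, with a function $g$ that is itself polynomial.

\begin{theorem}
\label{the:main}
For every $\eps > 0$ there is a function $f(k,d) = \OO(k^{27+\eps} d^{8+\eps})$ such that, for all positive integers $k$ and $d$, every graph with maximum degree at most $d$ and treewidth at least $f(k,d)$ has the $k \times k$-grid as an induced minor.
\end{theorem}

The number $27$ is three times the exponent in the grid minor theorem of Chuzhoy and Tan~\cite{CT}, and improvements of that exponent, such as the one announced in~\cite{Haj}, carry over.
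When $d \le \log^{1/5} k$, the bound of~\cite{Kor} is still the better one.

The best one can hope for is the fourth bound, since there are examples of treewidth $\Omega(k^2 d)$; see the end of Section~\ref{sec:cor}.
It would follow from a conjecture of Gartland and Lokshtanov on dominated balanced separators (see~\cite{BHKM}).
We do not prove the fourth bound, but we come within a factor that is polylogarithmic in the number of vertices.

\begin{theorem}
\label{the:linear}
Let $G$ be a graph with $n \ge 2$ vertices and maximum degree at most $d$.
If the $k \times k$-grid is not an induced minor of $G$, then the treewidth of $G$ is $\OO(k^{28} d \log^{19} n)$.
\end{theorem}

Aboulker, Adler, Kim, Sintiari, and Trotignon~\cite{AAKST} conjectured, and Korhonen~\cite{Kor} proved, that in bounded-degree graphs large treewidth is witnessed by an induced wall or an induced line graph of a wall, where walls may be subdivided.
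Here too the dependence on the degree becomes a fixed polynomial.

\begin{corollary}
\label{cor:wall}
There is a function $g$ such that every graph with maximum degree at most $d \ge 1$ and treewidth at least $g(k) \cdot d^9$ has an induced subgraph that is a $k \times k$-wall or the line graph of a $k \times k$-wall.
\end{corollary}

Theorem~\ref{the:linear} is strong enough to give the algorithmic consequence that motivated the linear bound in~\cite{BHKM}.

\begin{corollary}
\label{cor:alg}
Let $H$ be a fixed planar graph.
Maximum weight independent set can be solved in $2^{\OO(\sqrt{n} \log^{10} n)}$ time on $n$-vertex $H$-induced-minor-free graphs.
\end{corollary}

The fastest earlier algorithm that we know of is due to Korhonen and Lokshtanov~\cite{KL}.
It takes $2^{\tilde{\OO}(n^{2/3})}$ time and works also for non-planar $H$.
Bonnet and Chang~\cite{BC} showed that the problem is NP-hard already when $H$ is the $5 \times 5$-grid.

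\section{Preliminaries}
Graphs are finite and simple, logarithms written $\log$ are binary, and $d$ is always a positive integer.
For a set $X$ of vertices, $N[X]$ consists of $X$ and all neighbors of its vertices, and $N(X) = N[X] \setminus X$.
We identify paths and components with their vertex sets when convenient.
A set of vertices is \emph{connected} if it is nonempty and induces a connected subgraph.
The \emph{ball} of radius $r$ around $v$ is the set of vertices at distance at most $r$ from $v$.

A tree decomposition of $G$ assigns a bag of vertices to each node of a tree, so that the two ends of each edge share a bag and the nodes whose bags contain any given vertex form a nonempty subtree.
We write $\twp(G)$ for the smallest possible size of a largest bag, which is the treewidth of $G$ plus one.

We use two well-known facts.
\begin{enumerate}
\item[(F1)] If $\twp(G) \le \tau$ and $M \subseteq V(G)$, then $V(G) = V_1 \cup V_2$ for some sets such that $|V_1 \cap V_2| \le \tau$, no edge joins $V_1 \setminus V_2$ to $V_2 \setminus V_1$, and $|M \setminus V_i| \le 2|M|/3$ for $i = 1,2$~\cite{RS2}.
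\item[(F2)] There is a constant $c_1 > 0$ such that for every integer $m \ge 1$ some graph $H$ has at most $m$ edges, all degrees between $1$ and $3$, and $\twp(H) \ge c_1 m$. For large $m$ one takes a cubic expander; see~\cite{GM}.
\end{enumerate}

The next two lemmas are also standard.

\begin{lemma}
\label{lem:congestion}
Let $G$ and $H$ be graphs and let $X_u \subseteq V(G)$ be a connected set for each $u \in V(H)$.
Suppose that $X_u$ and $X_v$ intersect or are joined by an edge whenever $uv \in E(H)$, and that no vertex of $G$ lies in more than $c$ of the sets.
Then $\twp(G) \ge \twp(H)/c$.
\end{lemma}
\begin{proof}
In a tree decomposition of $G$, replace each bag $B$ by $\{u \in V(H) \mid X_u \cap B \neq \emptyset\}$.
The result is a tree decomposition of $H$, and each bag has grown by a factor of at most $c$.
\end{proof}

\begin{lemma}
\label{lem:minimal}
Let $T \subseteq V(G)$ with $1 \le |T| \le 3$, and let $S$ be an inclusion-minimal connected set containing $T$.
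Then $G[S]$ has maximum degree at most $3$.
\end{lemma}
\begin{proof}
Fix $v \in S$ and take a shortest path in $G[S]$ from $v$ to each vertex of $T$.
By minimality these paths cover $S$, and each of them contains at most one neighbor of $v$.
\end{proof}

\section{Proof of Theorem~\ref{the:main}}
We reduce Theorem~\ref{the:main} to the case of constant degree by proving the following.

\begin{theorem}
\label{the:sparse}
For every $\eps > 0$ there are constants $D$ and $c$ such that every graph $G$ of maximum degree at most $d$ has an induced subgraph $G'$ of maximum degree at most $D$ with
\[ \twp(G) \le c \cdot \twp(G')^{3+\eps} \cdot d^{8+\eps}. \]
\end{theorem}

A graph of treewidth $w$ is the union of two subgraphs whose components have $\OO(w d^2)$ vertices.
If one of these components has large treewidth, then we have a graph of large treewidth with few vertices, and we can sparsify it by sampling paths and taking shortcuts (Sections~\ref{sec:shortcut} and~\ref{sec:few}).
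Otherwise both subgraphs have small treewidth, and we can sparsify them one after the other by contractions (Sections~\ref{sec:layer} and~\ref{sec:contract}).

\subsection{Shortcutting paths}
\label{sec:shortcut}
Even if every vertex is adjacent to only a few paths of a family, it can have many neighbors on one of them.
We can shortcut that path through the vertex, but this may create the same problem elsewhere.
The next lemma takes the shortcuts in an order that prevents a cascade.
The averaging argument in its second part is the usual analysis of the greedy strategy in the cup game~\cite{DS}.

\begin{lemma}
\label{lem:shortcut}
Let $G$ have at most $n$ vertices, and let $P_1, \ldots, P_m$ be paths in $G$ such that every ball of radius $1$ meets at most $D$ of them.
Call $S \subseteq V(G)$ \emph{good} if for every $i$ the graph $G[S \cap N[P_i]]$ contains a path with the same ends as $P_i$.
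\begin{enumerate}
\item For every linear order of $V(G)$, there is a good set $S$ in which every vertex has at most $2D$ neighbors that come later in the order.
\item There is a good set $S$ such that $G[S]$ has maximum degree at most $2D(2 + \ln n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We maintain a set $S$, initially empty, and walks $W_1, \ldots, W_m$, initially $W_i = P_i$.
A vertex is \emph{pending} if it lies on one of the walks and is not in $S$.
As long as there is a pending vertex, we select one, say $v$, and add it to $S$.
Then, for each walk $W_i$ that contains at least three pending neighbors of $v$, we replace the part of $W_i$ strictly between the first and the last of them by the single vertex $v$.

Only vertices of $S$ are ever inserted into a walk.
Therefore the set of pending vertices only shrinks, and the pending vertices of $W_i$ all belong to $P_i$.
In particular, a vertex inserted into $W_i$ has a neighbor on $P_i$.
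The ends of the walks never change, so $S$ is good when the process stops.

Right after the step in which $v$ is selected, each walk contains at most two pending neighbors of $v$, and $W_i$ contains one only if $P_i$ meets $N[v]$.
Every vertex selected later is pending at this moment.
Thus
\begin{equation}
\label{eq:later}
\text{each vertex of $S$ has at most $2D$ neighbors that are selected after it.}
\end{equation}

For the first part, we always select the earliest pending vertex.
The vertices of $S$ are then selected in increasing order, and \eqref{eq:later} applies.

For the second part, we always select a pending vertex with the most neighbors in the current set $S$.
Let $v_1, v_2, \ldots$ be the vertices in the order of selection, and fix one of them, $v_t$.
For $1 \le j \le t$, let $a_j$ be the average, over $u \in \{v_j, \ldots, v_t\}$, of the number of neighbors of $u$ in $\{v_1, \ldots, v_{j-1}\}$.
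Let $j < t$.
All of $v_j, \ldots, v_t$ are pending when $v_j$ is selected, so $v_j$ contributes a largest term to $a_j$, and omitting this term does not increase the average.
By \eqref{eq:later}, counting also the edges to $v_j$ increases the sum of the other $t-j$ terms by at most $2D$.
Hence $a_{j+1} \le a_j + 2D/(t-j)$.
As $a_1 = 0$, we get $a_t \le 2D(1 + \ln n)$.
The number $a_t$ counts the neighbors of $v_t$ selected before it, and \eqref{eq:later} bounds the rest.
\end{proof}

The logarithm can be avoided if we control balls of radius $2$.

\begin{lemma}
\label{lem:twice}
Let $P_1, \ldots, P_m$ be paths in $G$ such that every ball of radius $2$ meets at most $D$ of them.
Then some induced subgraph of $G$ of maximum degree at most $4D$ contains paths $Q_1, \ldots, Q_m$ such that $Q_i$ has the same ends as $P_i$ and every vertex lies on at most $D$ of them.
\end{lemma}
\begin{proof}
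The first part of Lemma~\ref{lem:shortcut}, applied with an arbitrary order, gives a set $S$ and paths $P'_i \subseteq S \cap N[P_i]$.
Every ball of radius $1$ meets at most $D$ of the paths $P'_i$.
We apply the same statement to these paths in $G[S]$ with the reverse order, and get a set $S' \subseteq S$ and paths $Q_i \subseteq S' \cap N[P'_i]$.
In $G[S']$ every vertex has at most $2D$ later and at most $2D$ earlier neighbors.
A vertex of $Q_i$ is at distance at most $2$ from $P_i$, so no vertex lies on more than $D$ of the paths $Q_i$.
\end{proof}

\subsection{Sparsifying a graph with few vertices}
\label{sec:few}
We obtain paths by sampling them from a concurrent flow, an approach taken earlier by Grohe and Marx~\cite{GM} and, for induced substructures, in~\cite{KL,CCLMS}.
The flow comes from the approximate max-flow min-cut theorem for vertex capacities, which we use in the following form.

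\begin{theorem}[\cite{LR,FHL}, see also~\cite{GM}]
\label{the:flow}
There is a constant $c_0$ with the following property.
Let $n \ge 2$ and let $G$ be a nonempty graph with at most $n$ vertices.
There are a nonempty set $W \subseteq V(G)$ and, for all $x,y \in W$, a probability distribution $\mu_{x,y}$ on the paths from $x$ to $y$, such that if $x$ and $y$ are independent and uniform in $W$ and $P$ is drawn from $\mu_{x,y}$, then each vertex lies on $P$ with probability at most $c_0 \log n / \twp(G)$.
\end{theorem}

This is a normalization of the usual statement, which says that a graph of treewidth $w$ has a set of $\Theta(w)$ vertices, all pairs of which can simultaneously exchange $\Omega(1/(w \log w))$ units of flow under unit vertex capacities.

\begin{lemma}
\label{lem:sample}
Let $n \ge 2$, and let $G$ be a nonempty graph with at most $n$ vertices, maximum degree at most $d$, and $\twp(G) = w$.
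\begin{enumerate}
\item $G$ has an induced subgraph $G'$ of maximum degree $\OO(\log^2 n)$ with $\twp(G') = \Omega(w/(d \log^2 n))$.
\item For every integer $q \ge 1$, $G$ has an induced subgraph $G'$ of maximum degree at most $16q$ with $\twp(G') = \Omega(w/(q d^2 n^{1/q} \log n))$.
\end{enumerate}
The implied constants are absolute.
\end{lemma}
\begin{proof}
For the first part let $r = 1$ and $q = \lceil \log n \rceil$, so that $n^{1/q} \le 2$, and for the second part let $r = 2$.
In both cases we need $\twp(G') = \Omega(w/(q d^r n^{1/q} \log n))$.
Set
\[ p = \frac{2 d^r c_0 \log n}{w} \qquad\text{and}\qquad m = \left\lfloor \frac{1}{p \, (5n)^{1/q}} \right\rfloor . \]
If $m = 0$, then $w = \OO(d^r n^{1/q} \log n)$ and a single vertex serves as $G'$.
Otherwise $m = \Omega(w/(d^r n^{1/q} \log n))$, and we let $H$ be the graph given by (F2) for this $m$.

Take $W$ and $\mu$ from Theorem~\ref{the:flow}.
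Choose $\phi(x) \in W$ uniformly and independently for each $x \in V(H)$.
Then, independently for each edge $xy$ of $H$, oriented arbitrarily, draw a path $P_{xy}$ from $\mu_{\phi(x),\phi(y)}$.
A ball of radius $r$ has at most $2d^r$ vertices, so each path meets it with probability at most $p$.
By Vizing's theorem, $E(H)$ is a union of four matchings.
The paths belonging to one matching are mutually independent, so the probability that at least $q$ of them meet a given ball is at most $(mp)^q \le 1/(5n)$.
By the union bound over the four matchings and the at most $n$ balls, there is an outcome in which every ball of radius $r$ meets at most $4q$ paths.

If $r = 1$ we apply the second part of Lemma~\ref{lem:shortcut}, and if $r = 2$ we apply Lemma~\ref{lem:twice}, both with $D = 4q$.
This gives an induced subgraph $G'$ of the required maximum degree and, for each $xy \in E(H)$, a path $Q_{xy}$ in $G'$ between $\phi(x)$ and $\phi(y)$.
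Every vertex lies on at most $4q$ of these paths; for $r = 1$ this is because $Q_{xy} \subseteq N[P_{xy}]$.
For $x \in V(H)$, let $X_x$ be the union of the paths $Q_{xy}$ over the neighbors $y$ of $x$.
These sets are connected, the sets of adjacent vertices of $H$ intersect, and every vertex of $G'$ is in at most $8q$ of them.
Lemma~\ref{lem:congestion} gives $\twp(G') \ge c_1 m/(8q)$.
\end{proof}

Using the two parts in succession, we reach constant degree while losing only one factor of $d$.

\begin{lemma}
\label{lem:few}
For every $\eta > 0$ there are constants $D$ and $c$ such that every graph $G$ with at most $n$ vertices, $n \ge 2$, and maximum degree at most $d$ has an induced subgraph $G'$ of maximum degree at most $D$ with $\twp(G) \le c \cdot d \, n^{\eta} \cdot \twp(G')$.
\end{lemma}
\begin{proof}
Apply the first part of Lemma~\ref{lem:sample} to $G$, and the second part with $q = \lceil 2/\eta \rceil$ to the resulting graph.
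The final maximum degree is at most $16q$, and $\twp$ drops by a factor of
$\OO(d \log^2 n \cdot q \log^4 n \cdot n^{\eta/2} \log n)$, which is $\OO(d \, n^{\eta})$ for fixed $\eta$.
\end{proof}

\subsection{Layerings}
\label{sec:layer}
We need a version of the tree-partition theorem of~\cite{DO} with an extra connectivity property.
The proof follows the known recursion, with one additional step that provides this property.
We begin with the usual splitting step.

\begin{lemma}
\label{lem:split}
Let $\twp(G) \le \tau$ and $M \subseteq V(G)$.
There is a set $B \supseteq M$ with $|B| \le 3|M|$ such that $|N(C)| \le 9\tau$ for every component $C$ of $G - B$.
\end{lemma}
\begin{proof}
If $|M| < 3\tau$, take $B = M$.
For $|M| \ge 3\tau$ we prove the stronger bound $|B| \le 3|M| - 6\tau$ by induction on $|M|$.
If $|M| \le 9\tau$, again take $B = M$.
Otherwise let $V_1, V_2$ be given by (F1), and let $M_i = (M \cap V_i) \cup (V_1 \cap V_2)$.
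Then
\[ 3\tau \le |M|/3 \le |M_i| \le 2|M|/3 + \tau < |M| \quad\text{and}\quad |M_1| + |M_2| \le |M| + 2\tau . \]
Let $B_i$ be obtained by induction from $G[V_i]$ and $M_i$, and let $B = B_1 \cup B_2$.
We have $|B| \le 3(|M| + 2\tau) - 12\tau = 3|M| - 6\tau$.
Since $B_1$ and $B_2$ both contain $V_1 \cap V_2$, every component of $G - B$ is a component of some $G[V_i] - B_i$ and has the same neighbors there.
\end{proof}

A \emph{layering} of $G$ is a partition of $V(G)$ into sets $L_0, L_1, \ldots$ such that every edge lies inside one set or joins two consecutive sets.
The components of the graphs $G[L_i]$ are the \emph{cells} of the layering.

\begin{lemma}
\label{lem:layer}
Every graph $G$ with $\twp(G) \le \tau$ and maximum degree at most $d$ has a layering $L_0, L_1, \ldots$ such that
\begin{enumerate}
\item every cell has at most $108 \tau d$ vertices, and
\item for every $i$, each vertex of $L_{i+1}$ has neighbors in at most one cell of $L_i$.
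\end{enumerate}
\end{lemma}
\begin{proof}
We can assume that $G$ is connected.
We show by induction on $|V(G)|$ that for every nonempty set $M$ of at most $18 \tau d$ vertices there is such a layering with $M \subseteq L_0$.

Let $B$ be given by Lemma~\ref{lem:split}.
Start with $L_0 = B$, and as long as some vertex outside $L_0$ has neighbors in two different components of $G[L_0]$, add it to $L_0$.
Each addition decreases the number of components, so in the end $|L_0| \le 2|B| \le 108 \tau d$.

Consider a component $C$ of $G - B$.
Throughout the process, every component of $G[L_0]$ that meets $C$ also meets $N(C)$.
Hence adding a vertex of $C$ merges at least two components that meet $N(C)$.
There are initially at most $9\tau$ such components and their number never increases, so at most $9\tau$ vertices of $C$ are added.

It follows that every component $C'$ of $G - L_0$ satisfies $|N(C')| \le 18\tau$.
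The set $M'$ of the vertices of $C'$ that have a neighbor in $L_0$ is therefore of size at most $18 \tau d$, and it is nonempty as $G$ is connected.
We apply induction to $G[C']$ and $M'$ for each $C'$, and put the $i$th layers of all the resulting layerings into $L_{i+1}$.
All edges leaving $L_0$ end in $L_1$, so this is a layering.
Both properties hold for $L_0$ by construction and for the other layers by induction.
\end{proof}

\subsection{Sparsifying a subgraph of small treewidth}
\label{sec:contract}
We now use the technique of Korhonen~\cite{Kor}: contract small connected sets, pass to a subgraph of maximum degree $3$, and undo the contractions.
It relies on the following theorem of Chekuri and Chuzhoy.

\begin{theorem}[\cite{CC}]
\label{the:cc}
There is a constant $\delta > 0$ such that every graph $G$ has a subgraph $H$ of maximum degree at most $3$ with $\twp(H) \ge \twp(G)/\log^{\delta}(\twp(G) + 2)$.
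\end{theorem}

We write $\lambda(w) = \log^{\delta}(w+2)$.
The next lemma states the technique in a form that allows the sets to be rebuilt with overlaps.

\begin{lemma}
\label{lem:terminals}
Let $\twp(G) \le w$, and let $\mathcal{U}$ be a partition of $V(G)$ into connected sets of size at most $s$.
There are sets $T_U \subseteq U$ with $1 \le |T_U| \le 3$, for $U \in \mathcal{U}$, with the following property.
If $S \subseteq V(G)$, and $X_U$ for $U \in \mathcal{U}$ are connected sets with $T_U \subseteq X_U \subseteq S$ such that no vertex is in more than $c$ of them, then
\[ \twp(G[S]) \ge \frac{\twp(G)}{c \, s \, \lambda(w)} . \]
\end{lemma}
\begin{proof}
Let $G^*$ be the graph on $\mathcal{U}$ that results from contracting every part.
It is a minor of $G$, so $\twp(G^*) \le w$.
Expanding the parts in the bags of a tree decomposition of $G^*$ shows that $\twp(G^*) \ge \twp(G)/s$.
By Theorem~\ref{the:cc}, $G^*$ has a subgraph $H$ of maximum degree at most $3$ with $\twp(H) \ge \twp(G)/(s \lambda(w))$.
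For each edge $UU'$ of $H$, choose an edge of $G$ between $U$ and $U'$.
Let $T_U$ consist of the ends in $U$ of the chosen edges, or of one arbitrary vertex of $U$ if there are none.
The property follows by applying Lemma~\ref{lem:congestion} to $G[S]$ and $H$.
\end{proof}

It was observed in~\cite{BHKM} that this technique, combined with tree-partitions, can reduce the degrees in a subgraph of small treewidth at a polynomial cost.
The second property in Lemma~\ref{lem:layer} lets us pay for the treewidth of the subgraph only once.

\begin{lemma}
\label{lem:class}
Let $G$ have maximum degree at most $d$ and $\twp(G) \le w$, and let $F$ be a spanning subgraph of $G$ with $\twp(F) \le \tau$.
There is a set $S \subseteq V(G)$ such that $F[S]$ has maximum degree at most $19$ and
\[ \twp(G[S]) \ge \frac{\twp(G)}{864 \, \tau d^3 \lambda(w)^3} . \]
\end{lemma}
\begin{proof}
Let $L_0, \ldots, L_h$ be a layering of $F$ given by Lemma~\ref{lem:layer}.
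Its cells are connected in $G$, so Lemma~\ref{lem:terminals} gives a set $T_U$ for each cell $U$.

We first define sets $S_i \subseteq L_i$ for $i = h, \ldots, 0$, starting from $S_{h+1} = \emptyset$.
For a cell $U$ of $L_i$, let $A_U$ be the graph on $U$ in which two vertices are adjacent if they are adjacent in $F$ or have a common $F$-neighbor in $S_{i+1}$.
This graph is connected.
Let $S_U$ be an inclusion-minimal set that contains $T_U$ and is connected in $A_U$.
By Lemma~\ref{lem:minimal}, $A_U[S_U]$ has maximum degree at most $3$.
Let $S_i$ be the union of the sets $S_U$ over the cells of $L_i$, and finally let $S' = S_0 \cup \cdots \cup S_h$.

For a cell $U$ of $L_i$, let $X_U$ consist of $S_U$ and its $F$-neighbors in $S_{i+1}$.
By the definition of $A_U$, this set is connected in $G[S']$.
By the second property of the layering, every vertex is in at most two of the sets $X_U$.
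Hence
\[ \twp(G[S']) \ge \frac{\twp(G)}{216 \, \tau d \, \lambda(w)} . \]

Next we set $S = S'$ and shrink $S$ in two rounds, $j = 0$ and $j = 1$.
In round $j$, for every $i \equiv j \pmod 2$, each vertex of $S \cap L_{i+1}$ that has an $F$-neighbor in the current set $S \cap L_i$ chooses one such neighbor as its \emph{parent}.
Each parent forms with its children a connected set of at most $d+1$ vertices, and these sets are disjoint.
We complete them to a partition of $S$ with singletons and apply Lemma~\ref{lem:terminals} to $G[S]$.
Then we delete from $S$ the children that are not in the set $T_U$ of their part.
What remains of each part is connected and contains $T_U$.
So the round divides $\twp(G[S])$ by at most $2d\lambda(w)$, and it leaves every parent with at most $3$ children.
After both rounds we have the claimed bound on $\twp(G[S])$.

It remains to count the $F$-neighbors in the final set $S$ of a vertex $u \in S$.
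Let $U \subseteq L_i$ be the cell of $u$.
The neighbors in $L_i$ are neighbors of $u$ in $A_U[S_U]$, so there are at most $3$ of them.
The neighbors in $L_{i-1}$ lie in one cell $U'$ and have the common neighbor $u \in S_i$.
Thus they form a clique in $A_{U'}[S_{U'}]$, and there are at most $4$ of them.
Finally, let $v \in S \cap L_{i+1}$ be a neighbor of $u$.
Both vertices were present in the round $j \equiv i \pmod 2$, so $v$ chose a parent in that round.
This parent lies in $S_U$, and it is either $u$ or adjacent to $u$ in $A_U$, because $v \in S_{i+1}$ is a common neighbor.
There are at most $4$ such vertices, each with at most $3$ surviving children.
The total is at most $3 + 4 + 12 = 19$.
\end{proof}

\subsection{Combining the two cases}
The splitting of the edges by parity in the next proof is as in~\cite{ADOV,BHKM}.

\begin{proof}[Proof of Theorem~\ref{the:sparse}]
Choose $0 < \eta < 1/3$ so small that $3/(1-3\eta) \le 3 + \eps$ and $(8+4\eta)/(1-3\eta) \le 8 + \eps$.
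Let $D$ be the maximum of $38$ and the degree bound of Lemma~\ref{lem:few} for $\eta$.
Implied constants in this proof depend only on $\eps$.
We can assume that $G$ is nonempty.
Let $w = \twp(G)$, and let $t$ be the largest value of $\twp(G')$ over the induced subgraphs $G'$ of maximum degree at most $D$.

Take a layering $L_0, L_1, \ldots$ of $G$ from Lemma~\ref{lem:layer}.
For $j \in \{0,1\}$, let $F_j$ be the spanning subgraph of $G$ formed by the edges that lie inside $L_i$ or between $L_i$ and $L_{i+1}$ for some $i \equiv j \pmod 2$.
Every edge of $G$ is in $F_0$ or $F_1$.
By the second property of the layering, a component of $F_j$ is either a single vertex or a cell together with its neighbors in the next layer.
It therefore has at most $n = 216 \, w d^2$ vertices.

Let $\tau = \max(\twp(F_0), \twp(F_1))$.
This value is attained by a component of $F_0$ or $F_1$.
Applying Lemma~\ref{lem:few} to the subgraph of $G$ induced by the vertices of that component gives
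\begin{equation}
\label{eq:local}
\tau = \OO(t \, d \, n^{\eta}).
\end{equation}

On the other hand, we can apply Lemma~\ref{lem:class} to $G$ and $F_0$ to get a set $S$, and then to $G[S]$ and $F_1[S]$.
The resulting induced subgraph of $G$ has maximum degree at most $38$, so
\begin{equation}
\label{eq:global}
w = \OO(t \, \tau^2 d^6 \lambda(w)^6).
\end{equation}
Substituting \eqref{eq:local} into \eqref{eq:global} and using $\lambda(w)^6 = \OO(w^{\eta})$, we get $w = \OO(t^3 d^{8+4\eta} w^{3\eta})$.
By the choice of $\eta$, this gives $w = \OO(t^{3+\eps} d^{8+\eps})$.
\end{proof}

For constant degree, Korhonen's proof loses only a subpolynomial factor compared with the grid minor theorem.
Together with the bound $\OO(k^9 \log^{\OO(1)} k)$ of Chuzhoy and Tan, it gives the following.

\begin{theorem}[{\cite[Section~3]{Kor} and \cite{CT}}]
\label{the:const}
For every $D$ and every $\eps > 0$ there is a constant $c$ such that every graph with maximum degree at most $D$ and treewidth at least $c k^{9+\eps}$ has the $k \times k$-grid as an induced minor.
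\end{theorem}

\begin{proof}[Proof of Theorem~\ref{the:main}]
We can assume that $\eps \le 1$.
Let $G$ have maximum degree at most $d$ and no $k \times k$-grid induced minor, and let $G'$ be given by Theorem~\ref{the:sparse} for $\eps/20$.
Then $G'$ has no such induced minor either, so $\twp(G') = \OO(k^{9+\eps/20})$ by Theorem~\ref{the:const}.
As $(9+\eps/20)(3+\eps/20) \le 27 + \eps$, we get $\twp(G) = \OO(k^{27+\eps} d^{8+\eps})$.
\end{proof}

\section{Proofs of Theorem~\ref{the:linear} and the corollaries}
\label{sec:cor}

\begin{proof}[Proof of Theorem~\ref{the:linear}]
By the first part of Lemma~\ref{lem:sample}, $G$ has an induced subgraph $G'$ of maximum degree $\OO(\log^2 n)$ with $\twp(G) = \OO(d \log^2 n \cdot \twp(G'))$.
Theorem~\ref{the:main} with $\eps = 1/2$ gives $\twp(G') = \OO(k^{28} \log^{17} n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wall}]
Let $D$ and $c$ be the constants of Theorem~\ref{the:sparse} for $\eps = 1$.
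By~\cite[Corollary~1]{Kor}, there is a function $f_D$ such that the conclusion holds for all graphs of maximum degree at most $D$ and treewidth at least $f_D(k)$.
Set $g(k) = c \, (f_D(k)+1)^4$.
If $G$ has maximum degree at most $d$ and treewidth at least $g(k) \cdot d^9$, then the induced subgraph given by Theorem~\ref{the:sparse} has treewidth at least $f_D(k)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alg}]
Every planar graph is an induced minor of a sufficiently large grid, so the input graph excludes a fixed grid as an induced minor.
Let $q = \lceil \sqrt{n}/\log^9 n \rceil$.
We use the usual branching rule: if a vertex $v$ has degree at least $q$, we either delete $v$, or put $v$ into the solution and delete $N[v]$.
A branch consists of at most $n$ steps, of which at most $n/q$ are of the second kind.
So the number of leaves is at most $(n+1)^{n/q} = 2^{\OO(\sqrt{n} \log^{10} n)}$.
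At a leaf the maximum degree is less than $q$, and by Theorem~\ref{the:linear} the treewidth is $\OO(q \log^{19} n) = \OO(\sqrt{n} \log^{10} n)$.
Approximating the treewidth~\cite{Kor2} and running dynamic programming over the decomposition~\cite{AP} both take time single-exponential in the treewidth and polynomial in $n$.
\end{proof}

We end with the examples mentioned in the introduction.
Let $k,d \ge 3$, let $H$ be given by (F2) for $m = \lfloor (k^2-1)/4 \rfloor$, and let $s = \lfloor (d+1)/4 \rfloor$.
Form $G$ by replacing each vertex of $H$ with a clique of size $s$ and each edge of $H$ with all edges between the two cliques.
The maximum degree of $G$ is at most $4s - 1 \le d$.
Given a tree decomposition of $G$, listing in each bag the cliques that it fully contains gives a tree decomposition of $H$, so $\twp(G) \ge s \cdot \twp(H) = \Omega(k^2 d)$.
When a triangle-free graph is obtained as an induced minor of $G$, each of the at most $2m$ cliques contributes to at most two of its vertices.
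Since $4m < k^2$, the $k \times k$-grid is not an induced minor of $G$.

\end{document}
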